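\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathsf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{[\![#1]\!]}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{\bf Asymptotic Completeness for Compton Scattering\\ beyond the Cherenkov Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
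A particle with kinetic energy $\frac12p\cdot\m p$, the ``electron'', is coupled linearly to massless scalar bosons, the ``photons'', in three dimensions. The coupling strength is arbitrary and there is no infrared cutoff; the form factor behaves like $|k|^{\mu-1/2}$ with $0<\mu<1/4$. If the inverse mass tensor $\m$ has rank one or two, so that the electron moves along a line or in a plane, asymptotic completeness is proven at all energies. Every state, including those in which the electron starts out much faster than light, decays into free photons and a dressed electron in its ground state, which is strictly slower than light. For an electron moving in all three directions the same holds below any prescribed energy, provided one of its principal masses is large enough.
\end{abstract}

\noindent{\bf Contents}\\[4pt]
\begin{tabular}{rl}
1&Introduction\\
2&Fock Space and Notation\\
3&The Model and the Main Result\\
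4&Stationary States and Propagation Estimate for the Electron\\
5&Dressed One-Electron States\\
6&Propagation Estimates for Photons\\
7&Existence of the Wave Operator\\
8&Asymptotic Completeness\\
9&Outlook\\
A, B&Appendices
\end{tabular}

\section{Introduction}

A charge that moves faster than the waves to which it is coupled emits Cherenkov radiation. It is expected to do so until it has become slower than these waves. A non-relativistic electron coupled to photons is in this situation once its energy is large enough, and for an electron in a crystal, coupled to acoustic phonons, it is the typical situation. A scattering theory valid at all energies has to account for this process.

Fr\"ohlich, Griesemer and Schlein \cite{FGS} proved \emph{asymptotic completeness} (AC) for Compton scattering: at large times every state is a superposition of states consisting of a dressed electron and free photons. They assumed an infrared cutoff, a small coupling constant, and an energy so low that the speed of the electron stays below one third of the speed of light. They expected that the factor $1/3$ could be replaced by $1$. Beyond that point the basic mechanism of their proof is lost, since the electron can overtake photons it has emitted and can travel along with them.

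In this paper we prove AC without an infrared cutoff, at arbitrary coupling, and at energies arbitrarily far above the Cherenkov threshold. The Hamiltonian has the same form as in \cite{FGS},
\[
H=\Omega(p)+H_f+\phi(e^{-ik\cdot x}G)\qquad\text{on }L^2(\R^3)\otimes\F,
\]
where $\F$ is the photon Fock space and $H_f=\int|k|a^*(k)a(k)\,dk$. We take
\[
\Omega(p)=\tfrac12\,p\cdot\m p,\qquad G(k)=|k|^{\mu-1/2}\rho(|k|),\qquad 0<\mu<\tfrac14 .
\]
The matrix $\m\geq0$ is the inverse mass tensor. The function $\rho$ is an ultraviolet cutoff and contains the coupling constant. Our results, stated precisely in Theorem~\ref{thm:main}, are the following.
\begin{itemize}
\item If $\m$ has rank one or two, AC holds \emph{on the whole Hilbert space}. This is the model of an electron in a wire or in a layer, coupled to a field in the bulk. There is exactly one mass shell. It exists for all momenta, and its slope is everywhere smaller than the speed of light.
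\item Let $\m=\mathrm{diag}(M_1^{-1},M_2^{-1},M_3^{-1})$, and let $M_1$, $M_2$, $G$ and an energy $\Sigma$ be given. If $M_3$ is large enough, the same conclusions hold below $\Sigma$.
\end{itemize}
If $M_1$ is the smallest mass, the Cherenkov threshold of the bare electron is $M_1/2$, and the range treated in \cite{FGS} ends at $M_1/18$.

We do not prove AC above the threshold for an isotropic electron in three dimensions. Nor do we prove it for the infrared-singular exponent $\mu=0$, although our bound on the speed of the electron covers that exponent.

Dressed one-electron states and scattering states for massless bosons were constructed by Fr\"ohlich \cite{F1,F2} and Pizzo \cite{P}; see \cite{HHS} for dressed states at arbitrary coupling. For massive bosons, AC is known for confined systems \cite{DG} and, in the translation invariant case, below the two-boson threshold \cite{DM}. Without an infrared cutoff it is known for the weakly coupled spin-boson model \cite{DGK,FS}, and for atoms under an assumed bound on the photon number \cite{FS}. In the Cherenkov regime, De Roeck, Fr\"ohlich and Pizzo \cite{DFP} proved a form of instability of the embedded mass shell, and Duerinckx and Shirley \cite{DS} studied its decay for massive bosons. Both papers assume weak coupling. Fields that propagate in directions inaccessible to the particle appear in the friction model of Bruneau and De Bi\`evre \cite{BD}, whose quantum version is analyzed in \cite{DFS,DS}. That a cloud of soft phonons keeps the piezoelectric polaron subsonic was argued in the physics literature \cite{WGT}. We know of no earlier proof of AC for a massless field at energies where a freely moving particle can be faster than the field.

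We now describe the sections of the paper and the ideas of the proof.

In \emph{Sect.}~\ref{sec:speed} we show that the electron is slower than light \emph{on time average}, at every energy. We study limits of almost stationary states. Such a state cannot radiate. If $\m$ is singular, the energy of a photon can be varied without changing the recoil it causes. We use this to turn the absence of radiation into the vanishing of a family of Laplace transforms, and conclude that the state is a ground state of the representation it generates. Its speed is then at most $1$. If the speed were equal to $1$, the cloud of soft photons in the forward direction would be so large that a deformation of it would violate the ground state property. The resulting strict inequality is stable under small changes of $\m$.

In \emph{Sect.}~\ref{sec:des} we use this inequality to construct the dressed one-electron states, together with approximations that depend smoothly on the momentum.

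In \emph{Sect.}~\ref{sec:photons} we follow the one-photon amplitude $a(k)e^{-itH}\psi$. At most times $t\in[T,2T]$, every photon either belongs to a fixed compact set of states near the electron, or is outgoing and many wavelengths away from it. No uniform bound on the photon number is needed.

In \emph{Sect.}~\ref{sec:wave} we move the outgoing photons to a second Fock space, using a partition of unity in the manner of Derezi\'nski and G\'erard \cite{DG}. We show that a dressed electron accompanied by outgoing photons is close to a scattering state. As in \cite{F1,P}, the comparison dynamics has an infrared cutoff that decreases with time.

In \emph{Sect.}~\ref{sec:AC} the RAGE theorem identifies what remains near the electron with the dressed ground state. The final step is in the spirit of Enss' method \cite{E}.

\section{Fock Space and Notation}\label{sec:fock}

Let $\h=L^2(\R^3)$, and let $\F$ be the bosonic Fock space over $\h$, with vacuum $\vac$. We use $\Gamma$ and $\dG$ as in \cite{FGS}, and put
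\[
\phi(h)=a(h)+a^*(h),\quad N=\dG(1),\quad H_f=\dG(|k|),\quad P_f=\dG(k).
\]
The space $\D=\bigcap_nD(H_f^n)$ carries the norms $\|(H_f+1)^n\cdot\|$. Spectral projections are written $\one(\cdot)$. The symbol $O(x^{-\infty})$ means $O(x^{-n})$ for every $n$.

For $\psi\in\F$ let $A\psi$ be the $\F$-valued function $k\mapsto a(k)\psi$. Operators on $\h$ act on its variable $k$. Then $\dG(b)=A^*bA$ and $A\Gamma(b)=(b\otimes\Gamma(b))A$.

A bounded set $\mathcal Z\subset\h\otimes\F$ is called \emph{tight} if, for every $\eps>0$, there is an orthogonal projection $\pi$ of finite rank on $\h$ with $\|(1-\pi)Z\|\le\eps$ for all $Z\in\mathcal Z$. Tightness is preserved by finite sums, by uniform approximation, and by a fixed bounded operator on $\h$. A bounded sequence of operators on $\h$ that tends to zero strongly does so uniformly on a tight set. Functions that are dominated in norm by one $L^2$-function, and are equicontinuous on compact subsets of $\R^3\setminus\{0\}$, form a tight set. We have
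\begin{equation}\label{eq:compact}
1-\Gamma(\pi)\one(N\le n)\le\dG(1-\pi)+n^{-1}\dG(\pi),
\end{equation}
and $\Gamma(\pi)\one(N\le n)$ has finite rank. Hence a set of unit vectors $\psi$ is relatively compact if the vectors $A\psi$ form a tight set.

From Sect.~\ref{sec:photons} on we write $k=\omega n$ with $|n|=1$, and identify $\h$ with $L^2(\R_+\times S^2,d\omega\,dn)$ through multiplication by $\omega$. The generator of dilations is $D=i(\omega\partial_\omega+\frac12)$. As in \cite{JP,G}, we extend functions by zero to $\omega<0$, so that we can apply functions of the radial position $u=i\partial_\omega$. The factor $e^{-it\omega}$ increases $u$ by $t$. We fix a dyadic partition of unity $\sum_\lambda\chi_\lambda=1$ on $\R_+$, where $\lambda\in2^{\mathbb Z}$, $\chi_\lambda(\omega)=\chi_1(\omega/\lambda)$ and $0\le\chi_1\in C_0^\infty((\frac12,2))$. We also fix $\tilde\chi_\lambda=\tilde\chi_1(\cdot/\lambda)$ with $\tilde\chi_1\in C_0^\infty((\frac14,4))$ and $\tilde\chi_1\chi_1=\chi_1$.

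\section{The Model and the Main Result}\label{sec:model}

\begin{quote}
{\bf Hypothesis 1.} $G(k)=|k|^{\mu-1/2}\rho(|k|)$ with $0<\mu<1/4$. The function $\rho\in C^\infty([0,\infty))$ is real and has no zeros, and $|\rho^{(n)}(r)|\le C_ne^{-cr}$ for some $c>0$ and all $n\geq0$.
\end{quote}
An example is $\rho(r)=g\,e^{-r^2/\Lambda^2}$ with any $g\ne0$ and $\Lambda>0$. Hypothesis~1 is assumed throughout.

Let $\m$ be a real non-negative $3\times3$ matrix and $\Omega(p)=\frac12p\cdot\m p$. The Hamiltonian is the direct integral, over the total momentum $P\in\R^3$, of the operators
\[
H(P)=\Omega(P-P_f)+H_f+\phi(G)
\]
on $\F$. Let $E(P)=\inf\operatorname{spec}H(P)$. The velocity of the electron is $v(P)=\m(P-P_f)$, and
\begin{equation}\label{eq:shift}
H(P-k)=H(P)-k\cdot v(P)+\Omega(k).
\end{equation}
These objects depend only on $P$ modulo $\ker\m$. Compactness of sets of momenta is understood in this quotient. The pull-through formula reads
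\begin{equation}\label{eq:pull}
\big(H(P-k)+|k|\big)a(k)\psi=a(k)H(P)\psi-G(k)\psi .
\end{equation}

We also need a cutoff. Fix a smooth function $\chi^0$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $H_\sigma(P)$ be the operator on $\F$ with form factor $G_\sigma=\chi^0(|k|/\sigma)G$, and let $E_\sigma(P)$ be the bottom of its spectrum. For $\sigma=0$ we mean $H(P)$.

The following facts are standard. They hold uniformly in $\sigma\in[0,1]$ and for $\m$ and $\Omega(P)$ in bounded sets. The operator $H_\sigma(P)$ is self-adjoint and bounded below, and $\phi(G_\sigma)$ and $v(P)$ are infinitesimally bounded with respect to it. The iterated commutators of $H_\sigma(P)$ with $H_f$ are field operators. Therefore its resolvent maps $D(H_f^n)$ boundedly into $D(H_f^{n+1})$, and $\D=\bigcap_nD(H_\sigma(P)^n)$. Since $|P_f|\le H_f$, a bound on $E_\sigma(P)$ implies a bound on $\Omega(P)$. For $f\in C_0^\infty(\R)$, the Helffer--Sj\"ostrand formula shows that $f(H(P))$ is smooth in $P$ with bounded derivatives. Finally, after conjugation with $(\pm1)^N$ the resolvent of $H(P)$ improves positivity. So $E(P)$ is simple whenever it is an eigenvalue \cite{F2}. In that case $\Psi_P$ is the normalized eigenvector with $\ip{\vac}{\Psi_P}>0$, and $\Pi(P)$ is the projection onto it.

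A dressed electron and free photons of total momentum $P$ are described by a vector $\eta=(\eta_n)\in\F$ and by the Hamiltonian
\[
H^0(P)=E(P-P_f)+H_f .
\]
Given $\Sigma$, we call $\eta$ \emph{regular} if it lies in $\Ran\one(H^0(P)<\Sigma)$ and has finitely many photons, all with momenta in a compact subset of $\R^3\setminus\{0\}$. The scattering identification is
\[
I\eta=\sum_n\frac1{\sqrt{n!}}\int\eta_n(k_1,\dots,k_n)\,a^*(k_1)\cdots a^*(k_n)\Psi_{P-k_1-\dots-k_n}\,dk_1\cdots dk_n .
\]
This is the fiber at $P$ of the identification map of \cite{FGS}.

\begin{theorem}[Asymptotic completeness]\label{thm:main}
Let $\m_0\geq0$ have rank one or two, and let $\Sigma\in\R$. There are a neighborhood $\U$ of $\m_0$ in the set of non-negative matrices and a number $\beta<1$ such that the following holds for all $\m\in\U$ and all $P\in\R^3$.
\begin{itemize}
\item[(i)] If $E(P)\le\Sigma$, then $E(P)$ is a simple eigenvalue of $H(P)$, and $E(P-k)\ge E(P)-\beta|k|$ for all $k$.
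\item[(ii)] For every regular $\eta$ the limits
\[
W_\pm\eta=\lim_{t\to\pm\infty}e^{itH(P)}Ie^{-itH^0(P)}\eta
\]
exist. They extend to isometries on $\Ran\one(H^0(P)<\Sigma)$ that intertwine $H^0(P)$ and $H(P)$.
\item[(iii)] $\Ran W_\pm=\Ran\one(H(P)<\Sigma)$.
\end{itemize}
\end{theorem}

\begin{corollary}
Let $\m$ have rank one or two. For every $P$ the operators $W_\pm$ are unitary on $\F$, and so is the scattering matrix $W_+^*W_-$. The operator $H(P)$ has the simple eigenvalue $E(P)$ and is purely absolutely continuous on $\{\Psi_P\}^\perp$.
\end{corollary}

\begin{proof}
Take $\m=\m_0$ and let $\Sigma\to\infty$. On the sector with $n\ge1$ photons, $H^0(P)$ is multiplication by a locally Lipschitz function. By (i) its derivative with respect to $|k_1|$ is positive almost everywhere.
\end{proof}

\emph{Remark.} Integration over $P$ gives AC on $L^2(\R^3)\otimes\F$ in the sense of \cite{FGS}. Complex conjugation in momentum space exchanges $W_+$ and $W_-$, so we treat only $W_+$.

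\section{Stationary States and Propagation Estimate for the Electron}\label{sec:speed}

\emph{In this section $\mu=0$ is allowed.} In the first three subsections $\m$ has rank one or two. We write $k=q+k'$ with $q\in\Ran\m$ and $k'\in\ker\m$. Thus $H(P-k)=H(P-q)$, while $|k|$ takes all values in $[|q|,\infty)$ at fixed $q$.

\subsection{Limit States}

Fix $P$ and a real number $E$. Let $(\psi_j)$ be a sequence of unit vectors that is bounded in $\D$ and satisfies $(H(P)-E)\psi_j\to0$. We make it an exact eigenvector by passing to an ultrapower.

Fix a free ultrafilter on $\mathbb N$. Let $\hat\D$ be the space of bounded sequences in $\D$, with the inner product $\lim_j\ip{\varphi_j}{\varphi'_j}$ along the ultrafilter, modulo null vectors. Let $\K$ be its completion. By interpolation, a null vector tends to zero in every norm of $\D$. Hence every continuous operator on $\D$ acts on $\hat\D$, term by term. This applies to the resolvents of $H(P-q)$. Therefore
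\[
h_q=H(P-q)-E,\qquad L=h_0,
\]
are essentially self-adjoint on $\hat\D$. For $t\geq0$ the bounded operator $e^{-th_q}$ acts term by term and is real analytic in $q$. The class $\Psi$ of $(\psi_j)$ satisfies $L\Psi=0$.

For $\Phi=(\varphi_j)\in\hat\D$ we have
\[
\int|k_1|\cdots|k_n|\,\|a(k_1)\cdots a(k_n)\varphi_j\|^2dk\le\ip{\varphi_j}{H_f^n\varphi_j}.
\]
This is a Hilbert--Schmidt bound for the map from test functions to vectors, so it passes to the limit. There is thus a strongly measurable $\K$-valued function $a(k_1)\cdots a(k_n)\Phi$, obeying the same bound, that represents $a(f_1)\cdots a(f_n)\Phi$.

The pull-through formula and its iterates hold for these functions almost everywhere. To see this, multiply the formula for $\varphi_j$ by $(h_{\sum q_i}+\sum|k_i|+i)^{-1}$. Its coefficients are then norm continuous in the $k_i$, hence locally uniform limits of step functions, and the identity passes to the limit. Define $F_n$ by
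\[
a(k_1)\cdots a(k_n)\Psi=(-1)^nG(k_1)\cdots G(k_n)F_n(k_1,\dots,k_n).
\]
Since $G$ has no zeros, $F_n$ is locally square integrable where all $k_i\neq0$. With $F_0=\Psi$ we obtain
\begin{equation}\label{eq:hier}
\Big(h_{q_1+\dots+q_n}+\sum_i|k_i|\Big)F_n=\sum_iF_{n-1}(k_1,\dots,\widehat{k_i},\dots,k_n).
\end{equation}

\subsection{Stationary States are Ground States}

Call $\xi\in\K$ \emph{passive} if $\one(h_q<-|q|)\xi=0$ for all $q\in\Ran\m$. A \emph{product of length $n$} is a vector $e^{-t_nh_{Q_n}}\cdots e^{-t_1h_{Q_1}}\Psi$ with $t_l\ge0$ and $Q_l\in\Ran\m$. Let $\K_0$ be the closed span of all products. It reduces every $h_q$.

\begin{prop}\label{prop:passive}
On $\K_0$ we have $h_q+|q|\ge0$ for all $q\in\Ran\m$. Moreover $F_1(k)=(h_q+|k|)^{-1}\Psi$ almost everywhere, the inverse being taken in $\K_0$.
\end{prop}

\begin{proof}
Let $n\geq0$, and suppose that all products of length less than $n$ are passive. We show that those of length $n$ are passive. Write $c_i=|k_i|$ and assume $c_i>|q_i|$.

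\emph{Step 1.} For a permutation $\pi$ put $Q^\pi_l=\sum_{i\le l}q_{\pi i}$ and $T^\pi_l=h_{Q_l^\pi}+\sum_{i\le l}c_{\pi i}$. We claim that, for $j\le n$ and almost everywhere,
\begin{equation}\label{eq:Fj}
F_j=\sum_{\pi\in S_j}\int_{\R_+^j}e^{-t_jT_j^\pi}\cdots e^{-t_1T_1^\pi}\Psi\,dt .
\end{equation}
Each exponential acts on a passive vector, so the integrals converge. The right sides solve \eqref{eq:hier}. By induction on $j$, the difference of the two sides lies in $\ker(h_{\sum q_i}+\sum c_i)$. For fixed $q_i$ these kernels are orthogonal for different values of $\sum c_i$. A strongly measurable function is essentially separably valued. So the difference vanishes except on a null set and for countably many values of $\sum c_i$. This proves \eqref{eq:Fj}.

\emph{Step 2.} Put $m=n+1$ and $q=q_1+\dots+q_m$. For $\tau\in\R^n$ put $\tau_m=0$ and $\tau^*=\max_{i\le m}\tau_i$. If $\tau_{\pi1}\le\dots\le\tau_{\pi m}$, let $Y(\tau)$ be the product of length $n$ with $Q_l=Q_l^\pi$ and $t_l=\tau_{\pi(l+1)}-\tau_{\pi l}$. The function $Y$ is continuous, and by the induction hypothesis
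\begin{equation}\label{eq:Ybound}
\|Y(\tau)\|\le\exp\sum_{i\le m}|q_i|(\tau^*-\tau_i).
\end{equation}
By \eqref{eq:hier} and \eqref{eq:Fj},
\begin{equation}\label{eq:N}
\Big(h_q+\sum_{i\le m}c_i\Big)F_m=X(c_m):=\int_{\R^n}e^{-\sum_{i\le m}c_i(\tau^*-\tau_i)}\,Y(\tau)\,d\tau .
\end{equation}
The function $X$ is analytic for $\operatorname{Re}c_m>|q_m|$.

\emph{Step 3.} Let $f\in C_0^\infty((-\infty,-\kappa))$, and suppose that $c':=\sum_{i\le n}c_i$ satisfies $c'+|q_m|<\kappa$. Let $J\subset(|q_m|,\infty)$ be a compact interval whose interior contains $-c'-\supp f$. With a contour around $J$ in the half-plane $\operatorname{Re}z>|q_m|$, define
\[
\xi=\frac1{2\pi i}\oint(z+c'+h_q)^{-1}f(h_q)X(z)\,dz .
\]
By Cauchy's formula, for $c\in J$,
\[
f(h_q)X(c)-\xi=(c+c'+h_q)\,\frac1{2\pi i}\oint\frac{(z+c'+h_q)^{-1}f(h_q)X(z)}{z-c}\,dz .
\]
For almost every value of the other variables, $F_m$ is square integrable in $c_m\in J$. By \eqref{eq:N} we then have $\xi=(c+c'+h_q)Z(c)$ with $Z\in L^2(J;\K)$. The spectral measure $\nu$ of $h_q$ in $\xi$ therefore satisfies
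\[
\int d\nu(\lambda)\int_J\frac{dc}{(c+c'+\lambda)^2}<\infty .
\]
The inner integral is infinite for every $\lambda\in\supp f$. Hence $\xi=0$.

\emph{Step 4.} Inserting the definition of $X$, we have shown that
\[
\int_{\R^n}e^{\sum_{i\le n}c_i\tau_i}\,e^{\tau^*h_q}f(h_q)Y(\tau)\,d\tau=0 .
\]
By \eqref{eq:Ybound} the norm of the integrand is at most a constant times
\[
\exp\Big(-\sum_{i\le n}(c_i-|q_i|)(\tau^*-\tau_i)-(\kappa-c'-|q_m|)\tau^*\Big),
\]
which is integrable. For almost all $q_1,\dots,q_m$ with $\sum|q_i|<\kappa$, this two-sided Laplace transform thus vanishes on an open set of $(c_1,\dots,c_n)$. By uniqueness, $f(h_q)Y(\tau)=0$ for all $\tau$. By continuity this holds whenever $\sum|q_i|<\kappa$.

Now fix $q$ and $\kappa>|q|$. The partial sums $(Q_1,\dots,Q_n)$ of the admissible $q_i$ fill a non-empty open set. By analyticity in the $Q_l$, the operator $f(h_q)$ annihilates every product of length $n$. This completes the induction. The formula for $F_1$ is \eqref{eq:Fj} with $j=1$.
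\end{proof}

Let $\h_c\subset\h$ be the subspace of functions that depend only on $q$ and $|k|$.

\begin{lemma}\label{lm:fields}
If $h\in\h_c$ and $|k|^{-1/2}h\in\h$, then $a(h)$ and $a^*(h)$ map $\D_0=\K_0\cap\hat\D$ into $\K_0$.
\end{lemma}

\begin{proof}
The space $\D_0$ is invariant under all $h_q$. By \eqref{eq:shift} it is invariant under $L$ and under the components of $v$ and of $\dG(q)$. We have
\begin{gather*}
i[\dG(q),L]=\phi(iqG),\qquad i[\dG(q),\phi(h)]=\phi(iqh),\\
i[L,\phi(h)]=\phi(i|k|h)-\tfrac12\big(v\cdot\phi(iqh)+\phi(iqh)\cdot v\big)+\mathrm{const}.
\end{gather*}
Fix $0\ne e\in\Ran\m$. It follows that $\phi(h)\D_0\subset\D_0$ for $h=p(iq,i|k|)\,ie\cdot q\,G$, where $p$ is any real polynomial. It remains to show that these $h$ are dense in $\h_c\cap L^2(d\nu)$, where $d\nu=(1+|k|^{-1})dk$.

Suppose that $y$ belongs to this space and is orthogonal to all of them for the real part of the inner product. The function
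\[
(t,x)\mapsto\operatorname{Re}\int\overline{y}\;ie\cdot q\,G\;e^{i(q\cdot x+|k|t)}\,d\nu
\]
is real analytic, since $G$ decays exponentially. All its derivatives vanish at the origin, so it vanishes identically. It is the Fourier transform of the sum of two measures carried by opposite cones, and each of them must vanish. Since $y$ depends only on $(q,|k|)$ and $G$ has no zeros, $y=0$.
\end{proof}

\begin{corollary}\label{cor:noexc}
If $\m$ has rank one or two, $H(P)$ has no eigenvalue larger than $E(P)$.
\end{corollary}

\begin{proof}
Let $H(P)\psi=E\psi$, and apply the above to the constant sequence. Then $\K_0\subset\F$. The function $a(k)\psi=-G(k)F_1(k)$ depends only on $(q,|k|)$. So $\psi$ lies in the Fock space $\F_c$ over $\h_c$, and $\K_0\subset\F_c$. The projection onto $\K_0$ commutes with $H(P)$ and hence preserves $\D$. By Lemma~\ref{lm:fields} it commutes on $\D$ with the field operators of $\F_c$. As $\D$ is a core for them, it commutes with the Weyl operators, and $\K_0=\F_c$.

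On $\F=\F_c\otimes\F(\h_c^\perp)$ we have $H(P)=H(P-P')|_{\F_c}+H'$, where $H'\ge|P'|$ are the energy and momentum of the second factor. Proposition~\ref{prop:passive} gives $H(P)\ge E$.
\end{proof}

\subsection{The Speed of Light is not Attained}

\begin{prop}\label{prop:strict}
The vector $V=\ip{\Psi}{v\Psi}$ satisfies $|V|<1$.
\end{prop}

\begin{proof}
For a unit vector $e\in\Ran\m$ and $t>0$, Proposition~\ref{prop:passive} says that
\begin{equation}\label{eq:cone}
L+t(1-e\cdot v)+t^2\Omega(e)\ge0\qquad\text{on }\K_0 .
\end{equation}
Taking the expectation in $\Psi$ and letting $t\to0$ gives $|V|\le1$. Suppose that $V=e$ is a unit vector, and put $\xi=(1-e\cdot v)\Psi\in\D_0$.

\emph{Step 1.} If $\Xi\in D(L)$ and $L\Xi\in\K_0$, then
\begin{equation}\label{eq:CS}
|\ip\xi\Xi|^2\le\Omega(e)\ip\Xi{L\Xi}.
\end{equation}
Indeed, the component of $\Xi$ orthogonal to $\K_0$ lies in $\ker L$ and contributes to neither side. So we may assume $\Xi\in\K_0$. Take the expectation of \eqref{eq:cone} in $\Psi-t\Xi$, divide by $t^2$ and let $t\to0$. This gives $\ip\Xi{L\Xi}-2\operatorname{Re}\ip\xi\Xi+\Omega(e)\ge0$, and \eqref{eq:CS} follows by scaling $\Xi$. In particular $\xi\perp\ker L$.

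\emph{Step 2.} For $k'\ne0$ put
\[
T(k)=h_q+|k|,\qquad F(k)=T(k)^{-1}\Psi,\qquad f(k)=\ip\Psi{F(k)}.
\]
The function $f$ is positive and smooth, and $a(k)\Psi=-G(k)F(k)$. Let $w\ge0$ be a bounded function of $(q,|k|)$ with compact support in $\{k'\ne0\}$, and let $\Xi=\dG(w)\Psi$. Then $L\Xi=(a(wG)-a^*(wG))\Psi$. This lies in $\K_0$ by Lemma~\ref{lm:fields}, and
\begin{equation}\label{eq:cost}
\ip\Xi{L\Xi}=\tfrac12\ip\Psi{[\dG(w),a(wG)-a^*(wG)]\Psi}=\int w^2G^2f\,dk .
\end{equation}
To compute $\ip\xi\Xi$, let $\xi_\eps=(L+i\eps)^{-1}\xi\in\hat\D$. Since $\xi\perp\ker L$, we have $L\xi_\eps\to\xi$ in the graph norm of $L$. By $\Psi=T(k)F(k)$ and the pull-through formula,
\[
\ip{a(k)\xi_\eps}\Psi=\ip{a(k)L\xi_\eps}{F(k)}-G(k)\ip{\xi_\eps}{F(k)}.
\]
Hence
\[
\ip{L\xi_\eps}\Xi=\int wG\big(\ip{\xi_\eps}{a(k)\Psi}-\ip{a(k)\xi_\eps}\Psi\big)dk=-\int wG\ip{a(k)L\xi_\eps}{F(k)}\,dk .
\]
Now $a(k)\xi=-G(k)(1-e\cdot v+e\cdot\m k)F(k)$, and
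\[
1-e\cdot v+e\cdot\m k=e\cdot\nabla T(k)+(1-e\cdot k/|k|).
\]
The last term is non-negative. Letting $\eps\to0$ we obtain
\begin{equation}\label{eq:cov}
\ip\xi\Xi\ge\int wG^2\ip F{(e\cdot\nabla T)F}\,dk=-\int wG^2\,e\cdot\nabla f\,dk .
\end{equation}

\emph{Step 3.} Let $\eps>0$ be small. Write $k=re+k_\perp$ with $k_\perp\perp e$, and let
\[
S=\{k_\perp:|k_\perp|\le\eps^{3/2},\ |k'|\ge\tfrac12\eps^{3/2}\},\qquad y(r)=\int_Sf(re+k_\perp)\,dk_\perp .
\]
The area of $S$ is a constant times $\eps^3$. Let $y'_-=\max(-y',0)$, and choose
\[
wG^2=\frac{y'_-(r)}{r^{1-2\mu}y(r)}\,\one(\eps\le r\le1)\,\one(k_\perp\in S).
\]
On the support of $w$ we have $G^{-2}\le Cr^{1-2\mu}$. Put
\[
\mathcal I=\int_\eps^1\frac{(y'_-)^2}{r^{1-2\mu}y}\,dr .
\]
Then \eqref{eq:cov} gives $\ip\xi\Xi\ge\mathcal I$, and \eqref{eq:cost} gives $\ip\Xi{L\Xi}\le C\mathcal I$. By \eqref{eq:CS}, $\mathcal I\le C$ with $C$ independent of $\eps$. The Schwarz inequality now yields
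\begin{equation}\label{eq:fisher}
\sqrt{y(\eps)}\le\sqrt{y(r)}+Cr^{1-\mu},\qquad\eps\le r\le1 .
\end{equation}

\emph{Step 4.} By Jensen's inequality and $V=e$,
\[
f(k)\ge\ip\Psi{T(k)\Psi}^{-1}=\big(|k|-r+\Omega(k)\big)^{-1}.
\]
For $r=\eps$ and $k_\perp\in S$ this is at least $c\eps^{-2}$. So $y(\eps)\ge c\eps$.

On the other hand $f\le\|F\|$, and $\int|k|G^2\|F\|^2dk\le\ip\Psi{H_f\Psi}<\infty$. Hence there is $r\in[\eps^{2/3},2\eps^{2/3}]$ with $\int_S\|F\|^2dk_\perp\le Cr^{-1-2\mu}$. For this $r$ we have $y(r)\le C\eps^{3/2}r^{-1/2-\mu}$. Thus \eqref{eq:fisher} gives
\[
\eps\le C\big(\eps^{7/6-2\mu/3}+\eps^{4(1-\mu)/3}\big).
\]
Both exponents exceed $1$ because $\mu<1/4$. This is a contradiction for small $\eps$.
\end{proof}

\subsection{The Propagation Estimate}

\begin{theorem}[Propagation estimate for the electron]\label{thm:speed}
Let $\m_0\geq0$ have rank one or two, and let $\Sigma'\in\R$. There are a bounded neighborhood $\U$ of $\m_0$ and constants $\beta<1$, $\delta>0$, $C$ with the following properties. For all $\m\in\U$, all $P$, all unit vectors $e$, all $\sigma\in[0,\delta]$ and all intervals $\Delta\subset(-\infty,\Sigma']$ of length at most $\delta$,
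\begin{equation}\label{eq:speed}
\big\|\one(H_\sigma(P)\in\Delta)\,e\cdot v(P)\,\one(H_\sigma(P)\in\Delta)\big\|\le\beta .
\end{equation}
Moreover, with $X=\one(H(P)\le\Sigma')\,e\cdot v(P)\,\one(H(P)\le\Sigma')$ and $t\geq0$,
\begin{equation}\label{eq:speed2}
\Big\|\int_0^te^{isH(P)}Xe^{-isH(P)}\,ds\Big\|\le\beta t+C .
\end{equation}
\end{theorem}

\emph{Remark.} The integral in \eqref{eq:speed2} is the displacement of the electron in the direction $e$, compressed to energies below $\Sigma'$. The norm of $X$ itself is large if $\Sigma'$ is large.

\begin{proof}
Suppose that \eqref{eq:speed} fails for every choice of $\U$, $\beta$, $\delta$. Then there are $\m_j\to\m_0$, $\sigma_j\to0$, momenta $P_j$, and unit vectors $\psi_j$ whose spectral supports lie below $\Sigma'$ and have diameters tending to zero, such that
\[
\liminf|\ip{\psi_j}{\m_j(P_j-P_f)\psi_j}|\ge1 .
\]
The sequence $(\psi_j)$ is bounded in $\D$, and $\m_j^{1/2}P_j$ is bounded. After passing to a subsequence, $P_j\cdot\m_jP_j$ converges and $\m_jP_j\to\m_0P$ for some $P$. As operators on $\D$, the Hamiltonians then converge to $H(P)$ plus a constant, and the velocities converge to $v(P)$, both formed with $\m_0$. Along a further subsequence, $(H(P)-E)\psi_j\to0$ for some $E$. This contradicts Proposition~\ref{prop:strict}.

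Write $H=H(P)$. Let $f$ be real, smooth and supported in an interval of length $\delta$, with $\int f^2=1$. By \eqref{eq:speed},
\[
\bar X=\int f(H-\lambda)Xf(H-\lambda)\,d\lambda=\int|\hat f(s)|^2e^{isH}Xe^{-isH}\,ds
\]
has norm at most $\beta$. Replacing $X$ by $\bar X$ in \eqref{eq:speed2} changes the integral by at most $2\|X\|\int|s||\hat f(s)|^2ds$.
\end{proof}

From now on $\mu>0$, the energy $\Sigma$ is fixed, and $\U$ and $\beta$ are given by Theorem~\ref{thm:speed} with $\Sigma'=\Sigma+4$. The matrix $\m\in\U$ may be invertible.

\section{Dressed One-Electron States}\label{sec:des}

Let $\cO=\{Q:E(Q)<\Sigma+2\}$. Let $\F_\sigma\subset\F$ be the Fock space over $L^2(\{|k|\ge\sigma\})$. The next result contains Theorem~\ref{thm:main}(i). Its proof uses compactness through derivative bounds, as in \cite{GLL}.

\begin{theorem}\label{thm:des}
For $Q\in\cO$, $E(Q)$ is a simple eigenvalue of $H(Q)$, the vector $\Psi_Q\in\D$ is continuous in $Q$, and $E(Q-k)\ge E(Q)-\beta|k|$. For small $\sigma>0$, $E_\sigma(Q)$ is a simple eigenvalue of $H_\sigma(Q)|_{\F_\sigma}$. With $\Pi_\sigma(Q)$ the projection onto its eigenvector, we have, uniformly on $\cO$,
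\begin{gather}
|\nabla E_\sigma|\le\beta,\qquad|\partial^\alpha E_\sigma|\le C_\alpha\sigma^{1-|\alpha|}\ \ (\alpha\ne0),\qquad\|\partial^\alpha\Pi_\sigma\|\le C_\alpha\sigma^{-|\alpha|},\label{eq:smooth}\\
\|(H(Q)-E_\sigma)\Pi_\sigma\|+|E-E_\sigma|\le C\sigma^{1+\mu},\qquad\|\Pi_\sigma-\Pi\|\le C\sigma^\mu,\label{eq:approx}\\
\|\partial_k^\alpha a(k)\Pi_\sigma\|\le C_\alpha|k|^{\mu-3/2-|\alpha|}e^{-c|k|}.\label{eq:cloud}
\end{gather}
\end{theorem}

\begin{proof}
The function $E_\sigma-\Omega$ is concave, so $E_\sigma$ is locally Lipschitz. If $E_\sigma(Q)<\Sigma+4$, we use approximate ground states of $H_\sigma(Q)$ as trial states. By \eqref{eq:shift} and \eqref{eq:speed} this gives $E_\sigma(Q+k)\le E_\sigma(Q)+\beta|k|+\Omega(k)$. So $E_\sigma$ has slope at most $\beta$ wherever it is below $\Sigma+4$. Follow the segment from $Q-k$ towards $Q$ until $E_\sigma$ first reaches the value $E_\sigma(Q)$. As $E_\sigma\to E$ uniformly on $\cO$, we obtain for small $\sigma\geq0$
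\begin{equation}\label{eq:lip}
E_\sigma(Q-k)+|k|\ge E_\sigma(Q)+2b|k|,\qquad Q\in\cO,\quad b=\tfrac12(1-\beta).
\end{equation}
Let $E'_\sigma\geq E_\sigma$ be the bottom of the spectrum on $\F_\sigma$. The photons with $|k|<\sigma$ are free, so $E_\sigma(Q)\ge\inf_k(E'_\sigma(Q-k)+|k|)$. By \eqref{eq:lip} and the continuity of $E'_\sigma$, this forces $E'_\sigma(Q)=E_\sigma(Q)$.

Let $\psi\in\F_\sigma$ be a unit vector in the spectral subspace $H_\sigma(Q)\le E_\sigma(Q)+b\sigma$. The pull-through formula gives
\[
a(k)\psi=-G_\sigma(k)\int_0^\infty e^{-t(H_\sigma(Q-k)+|k|)}e^{tH_\sigma(Q)}\psi\,dt .
\]
For $|k|\geq\sigma$ the integrand has norm at most $e^{-tb|k|}$. For complex $k$ the real part of $H_\sigma(Q-k)$ is $H_\sigma(Q-\operatorname{Re}k)-\Omega(\operatorname{Im}k)$. So the integral is analytic, and bounded by $C/|k|$, in a complex ball of radius $c\min(|k|,1)$ around $k$. By Cauchy's estimates $\psi$ obeys the bounds \eqref{eq:cloud}. Since $\mu>0$, the vectors $A\psi$ form a tight set. Hence all these $\psi$ lie in one compact set.

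As $\sigma\to0$ and $Q$ converges, their limit points are ground states of a fiber of $H$. Such a ground state is unique. It follows that $\Psi_Q$ exists, and that the spectral subspace above is one-dimensional for small $\sigma$, uniformly on $\cO$. Thus $E_\sigma(Q)$ is a simple eigenvalue on $\F_\sigma$ with a gap at least $b\sigma$. Analytic perturbation theory in a complex ball of radius $c\sigma$ around $Q$ gives \eqref{eq:smooth}.

For $0\le\sigma'\le2\sigma$ we have $\|G_{\sigma'}-G_\sigma\|\le C\sigma^{1+\mu}$. Together with \eqref{eq:cloud} this yields
\[
\|(H_{\sigma'}(Q)-E_\sigma)\Pi_\sigma\|=\|\phi(G_{\sigma'}-G_\sigma)\Pi_\sigma\|\le C\sigma^{1+\mu}.
\]
Therefore $|E_\sigma-E_{\sigma/2}|\le C\sigma^{1+\mu}$, and the gap on $\F_{\sigma/2}$ gives $\|\Pi_\sigma-\Pi_{\sigma/2}\|\le C\sigma^\mu$. Summation over dyadic scales proves \eqref{eq:approx} and the continuity of $\Pi$. Continuity of $\Psi_Q$ in $\D$ follows by interpolation.
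\end{proof}

\section{Propagation Estimates for Photons}\label{sec:photons}

We write $H=H(P)$ and use the polar coordinates of Sect.~\ref{sec:fock}. On $\F$-valued functions of $(\omega,n)\in\R\times S^2$ define
\[
H_1=H(P-\omega n)+\omega .
\]
It describes the system together with one extra photon that does not interact. Let $g=\omega^{1/2+\mu}\rho(\omega)$ for $\omega>0$, and let $\psi_t=e^{-itH}\psi$. By \eqref{eq:pull}, $F_t=A\psi_t$ solves $i\partial_tF_t=H_1F_t+g\psi_t$. Hence, for $0\le t\le t'$,
\begin{align}
F_t&=e^{-itH_1}F_0-i\int_0^te^{-isH_1}g\psi_{t-s}\,ds,\label{eq:ret}\\
F_t&=e^{i(t'-t)H_1}F_{t'}+i\int_0^{t'-t}e^{isH_1}g\psi_{t+s}\,ds .\label{eq:adv}
\end{align}

Fix $\gamma\in C_0^\infty((-\infty,\Sigma+3))$ with $0\le\gamma\le1$, equal to $1$ on the part of all spectra below $\Sigma+2$. We also write $\gamma$ for the operator $\gamma(H(P-\omega n))$. If $\psi\in\Ran\one(H\le\Sigma+1)$, the pull-through formula gives
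\begin{equation}\label{eq:high}
(1-\gamma)A\psi=-g\int_0^\infty e^{-\tau H_1}(1-\gamma)e^{\tau H}\psi\,d\tau .
\end{equation}
For $\|\psi\|\le1$ the integral is bounded by $1$ and equicontinuous in $k$. So the vectors \eqref{eq:high} form a tight set. This statement and the next two lemmas are uniform in $P$ and in $\m\in\U$.

\subsection{A Free Photon Leaves the Electron}

\begin{lemma}\label{lm:prop}
There is $c>0$ such that, for all $t,r\ge0$, $a\in\R$ and $m\in\mathbb N$,
\begin{equation}\label{eq:prop}
\|\one(u\le a+ct-r)\,e^{-itH_1}\gamma\,\one(u\ge a)\|\le C_m(1+t+r)^{-m}.
\end{equation}
For $r\ge1$ and all $F$,
\begin{equation}\label{eq:kato}
\int_\R\|\one(|u|\le r)e^{-itH_1}\gamma F\|^2dt\le Cr\|F\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\gamma_1\in C_0^\infty((-\infty,\Sigma+4))$ with $0\le\gamma_1\le1$ and $\gamma_1\gamma=\gamma$. Fix $n$, and let $M(\omega)=e^{-i\tau H_1}\gamma_1$. A prime denotes $\partial_\omega$. Since $H_1'=1-n\cdot v(P-\omega n)$, Duhamel's formula and \eqref{eq:speed2} give
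\[
\operatorname{Re}(iM^*M')=\gamma_1\int_0^\tau e^{isH_1}H_1'e^{-isH_1}ds\;\gamma_1+\operatorname{Re}(i\gamma_1\gamma_1')\ge(1-\beta)\tau\gamma_1^2-C,
\]
with $C$ independent of $\tau$. For a unit vector $\xi$ and $\eps>0$ it follows that
\[
\|(M-i\eps M')\xi\|^2\le\big(1-2\eps(1-\beta)\tau\big)\|\gamma_1\xi\|^2+2C\eps+C_\tau\eps^2 .
\]
We fix $\tau$ so large that $\|M-i\eps M'\|\le1-2\eps$ for all small $\eps$.

Let $M_\ell$ be the entire approximation of $M$ from Lemma~\ref{lm:band}. For large $\ell$, Taylor's formula gives
\[
\|e^{-u/\ell}M_\ell e^{u/\ell}\|=\sup_\omega\|M_\ell(\omega-i/\ell)\|\le1-2/\ell+C/\ell^2\le e^{-1/\ell}.
\]
For $j\in\mathbb N$ we conclude that
\[
\|\one(u\le a+j/2-r)M_\ell^j\one(u\ge a)\|\le e^{-(j/2+r)/\ell}.
\]
Take $\ell=(j+r)^{1/2}$. Then $\|M^j-M_\ell^j\|=O(\ell^{-\infty})$, so the left side with $M$ in place of $M_\ell$ is $O((j+r)^{-\infty})$.

For $t=j\tau+t'$ with $0\le t'<\tau$ we have $e^{-itH_1}\gamma=M^je^{-it'H_1}\gamma$. By Lemma~\ref{lm:band}, the part of the last factor that lowers $u$ by more than $j/8+r/2$ is $O((j+r)^{-\infty})$. This proves \eqref{eq:prop} with $c=1/(4\tau)$.

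The same bound holds for $\gamma^2$. Hence $\|\one(|u|\le r)e^{-itH_1}\gamma^2\one(|u|\le r)\|$ has integral at most $Cr$ over $t\in\R$. The $TT^*$ argument gives \eqref{eq:kato}.
\end{proof}

In particular $\one(u\le r)e^{-itH_1}\gamma$ and $\one(u>r)e^{itH_1}\gamma$ tend to zero strongly as $t\to\infty$.

\begin{lemma}\label{lm:source}
Let $s\mapsto\xi_s\in\F$ be continuous with $\|\xi_s\|\le1$, and let
\[
R^\pm_\lambda=\int_0^te^{\mp isH_1}\gamma\chi_\lambda g\,\xi_s\,ds .
\]
Given $\Lambda$, we have for all $\lambda\le\Lambda$ and $\ell\ge1$, uniformly in $t\ge0$ and $\xi$,
\begin{equation}\label{eq:source}
\|\one(u\le\ell/\lambda)R^+_\lambda\|\le C_\Lambda\lambda^\mu\ell,\qquad\|\one(u>\ell/\lambda)R^-_\lambda\|\le C_\Lambda\lambda^\mu/\ell .
\end{equation}
For fixed $\Lambda$ and $\ell$, the sums of $\tilde\chi_\lambda\one(u\le\ell/\lambda)R^+_\lambda$ over arbitrary sets of $\lambda\le\Lambda$ form a tight set as $t$ and $\xi$ vary.
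\end{lemma}

\begin{proof}
By scaling, $\|\one(|u|\ge x)\chi_\lambda g\|\le C\lambda^{1+\mu}(1+\lambda x)^{-2}$. For the first bound let $x=(cs-\ell/\lambda)_+$, and split $\chi_\lambda g$ at $u=-x/2$. By \eqref{eq:prop} the integrand, multiplied by $\one(u\le\ell/\lambda)$, is at most $C\lambda^{1+\mu}(1+\lambda x)^{-2}$. For the second bound let $x=cs+\ell/\lambda$, split at $u=x/2$, and use the adjoint of \eqref{eq:prop}. This gives the same majorant. Integration over $s$ proves \eqref{eq:source}.

By the first bound, the terms with $\lambda<\lambda_0$ are uniformly small if $\lambda_0$ is small. In each of the finitely many remaining terms, the part $s>\tau$ of the integral is uniformly small if $\tau$ is large. The part $s\le\tau$ of $R^+_\lambda$ is bounded, equicontinuous in $k$ and supported in a fixed compact set, so it ranges over a tight set.
\end{proof}

\subsection{Absence of Excited States}

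\begin{prop}\label{prop:noexc}
After shrinking $\U$, the following holds for all $\m\in\U$ and all $Q$: the operator $H(Q)$ has no eigenvalue in $(E(Q),\Sigma+1]$.
\end{prop}

\begin{proof}
Let $\psi$ be a normalized eigenvector of a fiber, with eigenvalue $E\le\Sigma+1$. Then $F_t=e^{-itE}F$ with $F=A\psi$. We decompose
\[
F=(1-\gamma)F+\sum_{\lambda>\Lambda}\chi_\lambda\gamma F+\sum_{\lambda\le\Lambda}\tilde\chi_\lambda\big(\one(u\le\ell/\lambda)+\one(u>\ell/\lambda)\big)\chi_\lambda\gamma F .
\]
The first term ranges over a tight set. The second is $O(\Lambda^{-1/2})$, since $\|\omega^{1/2}F\|\le C$. For the terms with $u\le\ell/\lambda$ we let $t\to\infty$ in \eqref{eq:ret}. By Lemma~\ref{lm:source} their sum ranges over a tight set. For the terms with $u>\ell/\lambda$ we let $t'\to\infty$ in \eqref{eq:adv}. Their sum is at most $C_\Lambda/\ell$. So all such eigenvectors, for all $\m\in\U$ and all momenta, lie in one compact set.

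If the assertion were false, Theorem~\ref{thm:des} would give pairs of orthonormal eigenvectors for a sequence $\m_j\to\m_0$. As in the proof of Theorem~\ref{thm:speed}, a subsequence would converge to two orthonormal eigenvectors of one fiber Hamiltonian with $\m=\m_0$. This contradicts Corollary~\ref{cor:noexc} and the uniqueness of the ground state.
\end{proof}

From now on $\m\in\U$ and $P$ are fixed.

\subsection{The Photons at a Typical Time}

For large $T$ put
\[
K=T^a,\quad a=\mu/10,\qquad\av{X_t}=\Big(\frac1T\int_T^{2T}\|X_t\|^2dt\Big)^{1/2}.
\]
Let $\psi=f(H)\varphi$ be a unit vector, where $f\in C_0^\infty((-\infty,\Sigma))$ and $\varphi$ has finitely many photons with momenta in a compact subset of $\R^3\setminus\{0\}$. Such vectors are total in $\Ran\one(H<\Sigma)$. Writing $f(H)$ as a Fourier integral and using \eqref{eq:ret}, we obtain
\begin{equation}\label{eq:crude}
\|\omega^{1/2}F_t\|\le C,\qquad\|F_t\|+\|\omega^{-1/2}F_t\|\le C(1+t).
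\end{equation}

\begin{prop}\label{prop:quiet}
For every $\eps>0$ there are vectors $Z_t$, depending also on $T$ and ranging over one tight set, such that
\[
\limsup_{T\to\infty}\av{\one(D\le K^2)(F_t-Z_t)}\le\eps .
\]
\end{prop}

\begin{proof}
We put $(1-\gamma)F_t$ into $Z_t$. We choose $\Lambda$ so large that $\sum_{\lambda>\Lambda}\chi_\lambda\gamma F_t$ has norm at most $\eps/2$. By Lemma~\ref{lm:Du}, $\one(D\le K^2)\tilde\chi_\lambda\one(u>8K^2/\lambda)=O(K^{-\infty})$. By \eqref{eq:crude}, $\|\chi_\lambda F_t\|\le CT\lambda^{1/2}$. So it remains to consider
\[
\sum_{\lambda\le\Lambda}\tilde\chi_\lambda\one(u\le8K^2/\lambda)\chi_\lambda\gamma F_t .
\]

For $\lambda\le T^{-1/4}$ we use \eqref{eq:ret} and \eqref{eq:source}. Each term is at most $C(\lambda^{1/2}+\lambda^\mu K^2)$. Their sum is $O(T^{-1/8}+K^2T^{-\mu/4})$, which tends to zero.

For $\lambda>T^{-1/4}$ we split the range of $u$ at $\ell/\lambda$, with $\ell$ independent of $T$. For $\ell/\lambda<u\le8K^2/\lambda$ we use \eqref{eq:adv} with $t'=2T$. By \eqref{eq:kato}, \eqref{eq:source} and $\|\chi_\lambda F_{2T}\|\le C\lambda^{-1/2}$, the contribution to $\av{\cdot}$ is at most
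\[
\sum_{T^{-1/4}<\lambda\le\Lambda}\Big(\frac{CK}{\lambda T^{1/2}}+\frac{C_\Lambda\lambda^\mu}\ell\Big)\le CKT^{-1/4}+\frac{C'_\Lambda}\ell .
\]
We fix $\ell$ with $C'_\Lambda/\ell\le\eps/2$.

For $u\le\ell/\lambda$ we use \eqref{eq:ret}. Each term $\one(u\le\ell/\lambda)e^{-itH_1}\gamma\chi_\lambda F_0$ tends to zero and is bounded by $C\lambda^{1/2}$, so their sum tends to zero. The source terms range over a tight set by Lemma~\ref{lm:source}, and we put them into $Z_t$.
\end{proof}

\section{Existence of the Wave Operator}\label{sec:wave}

\subsection{Separating the Outgoing Photons}

On $\F\otimes\F=\F(\h\oplus\h)$ let $A$ and $B$ be the annihilation maps of the two factors, and $\tilde A=(A,B)$. Operators on the second factor carry the index $b$. We put
\[
Q=P-P_b,\qquad\tilde H=H(Q)+H_b,\qquad\tilde H_f=H_f+H_b .
\]
Thus $\tilde H(\psi\otimes\vac)=H\psi\otimes\vac$. For $\eta\in\Ran\one(H^0<\Sigma)$ let $\tilde\eta\in\F\otimes\F$ be the vector with components $\eta_n(k_1,\dots,k_n)\Psi_{P-\sum k_i}$, the $k_i$ being the variables of the second factor. The map $\eta\mapsto\tilde\eta$ is isometric and intertwines $H^0=H^0(P)$ with $\tilde H$. Its range is $\Ran\Pi(Q)\one(\tilde H<\Sigma)$, where we set $\Pi(Q)=0$ outside $\cO$.

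Let $\vartheta(x)=\frac{\sqrt\pi}2\int_{-\infty}^xe^{-y^2}dy$, which increases from $0$ to $\pi/2$. For $\kappa\ge1$ define
\[
\theta_\kappa=\begin{pmatrix}\cos\vartheta(D-\kappa)&-\sin\vartheta(D-\kappa)\\ \sin\vartheta(D-\kappa)&\cos\vartheta(D-\kappa)\end{pmatrix},\qquad U_\kappa=\Gamma(\theta_\kappa).
\]
The unitary $U_\kappa$ moves the photons with $D>\kappa$ to the second factor. Let $J_\kappa:\F\otimes\F\to\F$ be the adjoint of $\psi\mapsto U_\kappa(\psi\otimes\vac)$, and let $\mathcal E_\kappa=U_\kappa\tilde HU_\kappa^*-\tilde H$. The following lemma is proven in Appendix~\ref{app:comm}.

\begin{lemma}\label{lm:comm}
The operators $U_\kappa$ and $U_\kappa^*$ are bounded on each $D(\tilde H_f^n)$, uniformly in $\kappa$, and
\[
\|(\tilde H_f+1)^{-2}\mathcal E_\kappa\Phi\|\le C\|e^{-|D-\kappa|}\tilde A\Phi\|+O(\kappa^{-\infty})\|\Phi\| .
\]
\end{lemma}

\begin{lemma}\label{lm:ident}
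Let $\eta$ be regular and $\eta_t=e^{-itH^0}\eta$. If $\kappa(t)\to\infty$ and $\kappa(t)/t\to0$ as $t\to\infty$, then
\[
\one(D\le\kappa(t))B\tilde\eta_t\to0,\qquad U_{\kappa(t)}^*\tilde\eta_t-I\eta_t\otimes\vac\to0 .
\]
\end{lemma}

\begin{proof}
We may assume that $\eta$ has exactly $n$ photons. Approximate $\tilde\eta$ in $L^2(dk;D(H_f^{n/2}))$ by finite sums of terms $y(k_1,\dots,k_n)\xi$. Here $\xi\in\D$ has finitely many photons, and $y$ is smooth, symmetric and supported in a fixed compact set on which $k_i\ne0$ and $Q\in\cO$. The time evolution is multiplication by the scalar function $e^{-itH^0}$, so the error is uniform in $t$ in both assertions. It suffices to treat one term.

Let $D_i$ act on $k_i$. As $E$ is Lipschitz, on smooth functions we have
\[
e^{itH^0}D_ie^{-itH^0}=D_i+tw_i,\qquad w_i=|k_i|-k_i\cdot\nabla E(Q).
\]
So $t^{-1}e^{itH^0}D_ie^{-itH^0}\to w_i$ in the strong resolvent sense. On $\supp y$ we have $w_i\ge(1-\beta)|k_i|\ge c>0$. Hence $\one(D_i\le ct/2)e^{-itH^0}y\to0$, which proves the first assertion.

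Conjugation with $U_\kappa^*$ turns a creation operator $b^*(h)$ of the second factor into $a^*(\sin\vartheta(D-\kappa)h)+b^*(\cos\vartheta(D-\kappa)h)$. By what we have just shown, the sines may be replaced by $1$ and the cosines by $0$. Since $\theta_\kappa\to1$ strongly, $U_\kappa^*(\xi\otimes\vac)\to\xi\otimes\vac$. All vectors involved have a bounded number of photons, so the second assertion follows.
\end{proof}

\subsection{Outgoing States are Scattering States}

Recall that $K=T^a$. The function $\chi^T(\omega)=\chi^0(T^3\omega)(1-\chi^0(2\omega/K^{1/2}))$ is supported in $[T^{-3},K^{1/2}]$. Define the contraction
\[
O_T=\one(N_b\le T^3)\,\Gamma_b\big(\chi^T\one(D\ge K^2)\big).
\]
For every $\Phi$ we have
\begin{equation}\label{eq:OT}
\|(1-O_T)\Phi\|\le T^{-3/2}\|B\Phi\|+\|\one(\chi^T\ne1)B\Phi\|+\|\one(D<K^2)B\Phi\| .
\end{equation}
Let $R=(H-E(P)+1)^{-1}$.

\begin{prop}\label{prop:cook}
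For all large $T$ and all regular $\eta$ with $\|\eta\|\le1$,
\[
\limsup_{s\to\infty}\big\|R^2\big(e^{isH}Ie^{-isH^0}\eta-J_K\tilde\eta\big)\big\|\le CK^{-\mu/2}+2\|(1-O_T)\tilde\eta\| .
\]
The constant $C$ is independent of $T$ and $\eta$.
\end{prop}

\begin{proof}
\emph{Step 1: the comparison dynamics.} For $j\ge0$ let
\[
\sigma_j=2^{-j}K^{-1},\qquad K_j=2^{aj/12}K,\qquad s_0=0,\quad s_{j+1}=s_j+\sigma_j^{-1-\mu/2}.
\]
Every power of $T$ is bounded by a power of $1/\sigma_j$, and $K_j\geq\sigma_j^{-a/12}$. We call a quantity \emph{negligible} if it is $O(\sigma_j^m)$ for every $m$, uniformly in $T$, $j$ and $\eta$.

Choose a smooth $\zeta$ with compact support in $\cO$, $0\le\zeta\le1$, and $\zeta=1$ where $E\le\Sigma$. For $s_j\le s<s_{j+1}$ put $\sigma(s)=\sigma_j$ and
\[
\Phi(s)=e^{-isH_b-iS(Q)}\,\Pi_{\sigma_j}(Q)\cdots\Pi_{\sigma_0}(Q)\zeta(Q)\,O_T\tilde\eta,\qquad S=\int_0^sE_{\sigma(s')}\,ds' .
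\]
By \eqref{eq:approx}, $|S-sE|\le C\sum_j\sigma_j^{\mu/2}$, and the product of projections differs from $\Pi$ by at most $C\sum_j\sigma_j^\mu$. Since $\zeta\Pi\tilde\eta=\tilde\eta$,
\begin{equation}\label{eq:close}
\|\Phi(s)-e^{-is\tilde H}\tilde\eta\|\le CK^{-\mu/2}+\|(1-O_T)\tilde\eta\|\qquad\text{for all }s\ge0 .
\end{equation}

\emph{Step 2: no photon is near the separating surface.} We claim that
\begin{equation}\label{eq:empty}
\|e^{-|D-\kappa|}\tilde A\Phi(s)\|\ \text{ is negligible for }s_j\le s<s_{j+1},\ K_j\le\kappa\le K_{j+1}.
\end{equation}
By \eqref{eq:cloud}, $\|D^mA\Pi_\sigma\|\le C_m$. So $\one(D\ge K_j/2)A\Phi(s)$ is negligible. Since $\|B\Phi(s)\|\le T^{3/2}$, it suffices to show that $\one(D\le3K_j)\chi_\lambda B\Phi(s)$ is negligible for each of the $O(\log T)$ dyadic $\lambda\in[T^{-3}/2,2K^{1/2}]$. Put
\[
y=\frac{K^2}{32\lambda}+\frac{(1-\beta)s}8 .
\]
For large $T$ we have
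\begin{equation}\label{eq:y}
\lambda y\ge12K_j,\qquad\sigma_jy\ge c\,\sigma_j^{-\mu/2}.
\end{equation}
The first inequality is clear if $2^{aj/12}\le K^{1/2}$. Otherwise $2^j\ge T^6$, and $\lambda s\ge cT^{-3}2^jK\ge c2^{j/2}K$. The second follows from $y\ge cK^{3/2}$ if $j=0$, and from $s\ge\sigma_{j-1}^{-1-\mu/2}$ if $j\ge1$.

The vector $BO_T\tilde\eta$ is obtained by applying $\chi^T\one(D\ge K^2)$ to a vector of norm at most $T^{3/2}$. By Lemma~\ref{lm:Du} and \eqref{eq:y},
\begin{equation}\label{eq:start}
\one\big(u\le K^2/(8\lambda)-y\big)\chi_\lambda BO_T\tilde\eta\ \text{ is negligible.}
\end{equation}
Next, $\chi_\lambda B\Phi(s)=M(\omega)\chi_\lambda BO_T\tilde\eta$, where, for fixed $n$, $Q$ and $H_b$,
\[
M(\omega)=e^{-is(H_b+\omega)-iS(Q-\omega n)}\,(\Pi_{\sigma_j}\cdots\Pi_{\sigma_0}\zeta)(Q-\omega n).
\]
We may multiply $M$ by a smooth cutoff that equals $1$ on $[0,K^{1/2}]$ and is supported within distance $1$ of this interval. Write $M(\omega)=\int\hat M(x)e^{-ix\omega}dx$. The factor $e^{-ix\omega}$ shifts $u$ by $x$.

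Let $x\le(1-\beta)s/2-y$ and $d=(1-\beta)s-x$, so that $d\ge y+(1-\beta)s/2$. By \eqref{eq:smooth}, the phase in the integral for $\hat M(x)$ has first derivative at least $d$ in modulus, and its $l$-th derivative is $O(d\sigma_j^{1-l})$ for $l\geq2$. The $l$-th derivative of the amplitude is $O(\sigma_j^{-l})$, because the factors have norm at most $1$ and $\sum_{i\le j}\sigma_i^{-1}\le2\sigma_j^{-1}$. Integration by parts gives $\|\hat M(x)\|\le C_mK^{1/2}(\sigma_jd)^{-m}$. By \eqref{eq:y}, these $x$ make a negligible contribution to $M$.

Combining this with \eqref{eq:start}, we see that $\chi_\lambda B\Phi(s)$ is negligible on
\[
u\le\frac{K^2}{8\lambda}-y+\frac{(1-\beta)s}2-y=2y .
\]
By Lemma~\ref{lm:Du} it is negligible on $D\le\lambda y/4$. This region contains $D\le3K_j$, so \eqref{eq:empty} is proven.

\emph{Step 3: Cook's argument.} For $s_j\le s<s_{j+1}$ let $Y(s)=R^2e^{isH}J_{K_j}\Phi(s)$. Then
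\[
Y'(s)=iR^2e^{isH}J_{K_j}\big(\mathcal E_{K_j}+H(Q)-E_{\sigma_j}(Q)\big)\Phi(s).
\]
The operator $R^2J_\kappa(\tilde H_f+1)^2$ is bounded uniformly in $\kappa$. By Lemma~\ref{lm:comm}, \eqref{eq:empty} and \eqref{eq:approx}, $\|Y'(s)\|\le C\sigma_j^{1+\mu}$. The integral over the interval is $O(\sigma_j^{\mu/2})$.

At $s_{j+1}$ the vector $\Phi$ jumps by $O(\sigma_j^\mu)$. The change from $K_j$ to $K_{j+1}$, applied to $\Phi=\Phi(s_{j+1}-0)$, is at most
\[
\int_{K_j}^{K_{j+1}}\|\dG(\theta_\kappa^*\partial_\kappa\theta_\kappa)\Phi\|\,d\kappa\le C\int_{K_j}^{K_{j+1}}\|e^{-|D-\kappa|}\tilde A\Phi\|^{1/2}\|(N+N_b+1)^{3/2}\Phi\|^{1/2}d\kappa .
\]
This is negligible by \eqref{eq:empty}, since $N+N_b\le H_f/\sigma_j+T^3$ on $\Phi$.

Summing over $j$ gives $\|Y(s)-Y(0)\|\le CK^{-\mu/2}$. We now apply \eqref{eq:close} at time $0$ and at time $s$. Lemma~\ref{lm:ident} applies because $K_j/s_j\to0$, and the proposition follows.
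\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\eta$ be a regular unit vector and $W(t)=e^{itH}Ie^{-itH^0}$. By Lemma~\ref{lm:ident} with $\kappa(T)=K^2$, and by \eqref{eq:OT}, $(1-O_T)\tilde\eta_T\to0$. Proposition~\ref{prop:cook}, applied to $\eta_T$, shows that
\[
\limsup_{s\to\infty}\|R^2W(T+s)\eta-R^2e^{iTH}J_K\tilde\eta_T\|\to0\qquad(T\to\infty).
\]
So $R^2W(t)\eta$ is Cauchy. The vectors $W(t)\eta$ are bounded in $D(H^2)$, and by interpolation they converge. Lemma~\ref{lm:ident} gives $\|I\eta_t\|\to1$, so $W_+$ is isometric. Regular vectors are dense in $\Ran\one(H^0<\Sigma)$ and invariant under $e^{-itH^0}$. This gives the extension and the intertwining relation.
\end{proof}

\section{Asymptotic Completeness}\label{sec:AC}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
The space $\Ran W_+$ is closed, reduces $H$, and is contained in $\Ran\one(H<\Sigma)$. It suffices to show that it contains every vector $\psi=f(H)\varphi$ considered in Proposition~\ref{prop:quiet}. Put
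\[
\Phi_t=U_K(\psi_t\otimes\vac).
\]
Up to an isometry acting on the values, $A\Phi_t=\cos\vartheta(D-K)F_t$ and $B\Phi_t=\sin\vartheta(D-K)F_t$. All limits below are taken as $T\to\infty$.

\emph{Step 1: the second factor contains only outgoing photons.} The operators $e^{-|D-K|}$ and $\sin\vartheta(D-K)$ tend to zero strongly, hence uniformly on tight sets. On $D>K^2$ the functions $e^{-|D-K|}$ and $\cos\vartheta(D-K)$ are $O(K^{-\infty})$, while $\|F_t\|\le CT$. Proposition~\ref{prop:quiet} therefore gives
\begin{equation}\label{eq:step1}
\av{e^{-|D-K|}\tilde A\Phi_t}\to0,\qquad\av{\one(D\le K^2)B\Phi_t}\to0 .
\end{equation}
By \eqref{eq:shiftD} in Appendix~\ref{app:comm}, the operators $\omega^{\pm1/2}\sin\vartheta(D-K)\omega^{\mp1/2}$ are bounded uniformly in $K$. So \eqref{eq:crude} gives $\|\one(\chi^T\ne1)B\Phi_t\|\le C(T^{-1/2}+K^{-1/4})$. By \eqref{eq:OT},
\begin{equation}\label{eq:out}
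\av{(1-O_T)\Phi_t}\to0 .
\end{equation}
Proposition~\ref{prop:quiet} also shows that $A\Phi_t$ is arbitrarily close, in $\av\cdot$, to a tight set. By \eqref{eq:compact}, for every $\eps>0$ there is a projection $C_\eps$ of finite rank on the first factor with
\begin{equation}\label{eq:core}
\limsup\av{(1-C_\eps)\Phi_t}\le\eps .
\end{equation}

\emph{Step 2: the two factors evolve independently.} We have $i\partial_t\Phi_t=(\tilde H+\mathcal E_K)\Phi_t$. By Lemma~\ref{lm:comm}, $(\tilde H_f+1)^2\mathcal E_K\Phi_t$ is bounded uniformly in $t$ and $K$. By the same lemma and \eqref{eq:step1}, $\av{(\tilde H_f+1)^{-2}\mathcal E_K\Phi_t}\to0$. Interpolation gives $\av{\mathcal E_K\Phi_t}\to0$, and hence
\begin{equation}\label{eq:free}
\av{\Phi_{t+s}-e^{-is\tilde H}\Phi_t}\to0\qquad\text{for every }s\in\R .
\end{equation}
Choose $f_1\in C_0^\infty((-\infty,\Sigma))$ with $f_1f=f$. Integrating \eqref{eq:free} against its Fourier transform gives $\av{(1-f_1(\tilde H))\Phi_t}\to0$. Thus
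\begin{equation}\label{eq:energy}
\av{\one(\tilde H\ge\Sigma)\Phi_t}\to0 .
\end{equation}

\emph{Step 3: the first factor is in its ground state.} Let $f_2\in C_0^\infty((-\infty,\Sigma+1))$ be real and equal to $1$ on the part of all spectra below $\Sigma$. Put
\[
X(Q)=f_2(H(Q))(1-\Pi(Q))C_\eps,\qquad X_\tau(Q)=\frac1\tau\int_0^\tau e^{isH(Q)}X(Q)e^{-isH(Q)}ds .
\]
The operator $X(Q)$ is compact, norm continuous in $Q$, and zero outside a compact set. By Proposition~\ref{prop:noexc} its range lies in the continuous subspace of $H(Q)$. The RAGE theorem gives $\|X_\tau(Q)\|\to0$ as $\tau\to\infty$, for each $Q$. The function $\tau\|X_\tau(Q)\|$ is subadditive in $\tau$ and continuous in $Q$, so the convergence is uniform in $Q$.

By \eqref{eq:free}, for each fixed $\tau$ the averages over $[T,2T]$ of $\ip{\Phi_t}{X\Phi_t}$ and of $\ip{\Phi_t}{X_\tau\Phi_t}$ differ by $o(1)$. Hence the first average tends to zero. Using \eqref{eq:core} and \eqref{eq:energy}, and then letting $\eps\to0$, we obtain
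\begin{equation}\label{eq:ground}
\av{(1-\Pi(Q))\Phi_t}\to0 .
\end{equation}

\emph{Step 4.} By \eqref{eq:out}, \eqref{eq:energy} and \eqref{eq:ground}, we can choose a time $t\in[T,2T]$ and a regular $\eta$ with $\|\eta\|\le1$, both depending on $T$, such that
\[
\|\Phi_t-\tilde\eta\|+\|(1-O_T)\tilde\eta\|\to0 .
\]
Since $J_K\Phi_t=\psi_t$, Proposition~\ref{prop:cook} gives $\|R^2(W_+\eta-\psi_t)\|\to0$. The distance from $R^2\psi_t$ to $\Ran W_+$ does not depend on $t$, so it is zero. Hence $R^2\psi\in\Ran W_+$, and therefore $\psi\in\Ran W_+$.
\end{proof}

\section{Outlook}

Sections \ref{sec:des} to \ref{sec:AC} use the mass tensor only through Theorem~\ref{thm:speed} and Proposition~\ref{prop:noexc}. For an isotropic electron these two statements are what is missing. There the energy of a photon is fixed by the recoil, and the absence of radiation gives information only on the light cone. Our proof of Proposition~\ref{prop:passive} needs its interior.

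For $\mu=0$ the bound on the speed of the electron holds. The dressed states, however, do not lie in Fock space, and the scattering states have to be built as in \cite{P}. For large $\mu$ and weak coupling we expect the mass shell to end at a momentum where its slope equals the speed of light. A proof of AC would then have to exclude an infinite sequence of emissions converging to that endpoint.

\appendix
\section{Localization in $u$ and $D$}

\begin{lemma}\label{lm:band}
Let $M(\omega)$ be an operator-valued function on $\R$ that is bounded together with all its derivatives. For $\ell\ge1$ there is an entire function $M_\ell$ such that $\|M-M_\ell\|+\|M'-M_\ell'\|=O(\ell^{-\infty})$ on $\R$, $\|M_\ell''\|\le C$ for $|\operatorname{Im}\omega|\le1/\ell$, and $M_\ell$ shifts $u$ by less than $\ell$. In particular $\|\one(u\le a-\ell)M\one(u\ge a)\|=O(\ell^{-\infty})$.
\end{lemma}

\begin{proof}
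Let $M_\ell$ be the convolution of $M$ with $\ell\varphi(\ell\,\cdot)$, where $\int\varphi=1$ and $\hat\varphi\in C_0^\infty((-1,1))$ is constant near $0$. All higher moments of $\varphi$ vanish, and Taylor's formula gives the first bound. The second follows from $\sup_{|y|\le1}\|\varphi(\cdot+iy)\|_1<\infty$.
\end{proof}

\begin{lemma}\label{lm:Du}
Let $\chi$ range over a bounded subset of $C_0^\infty((\frac14,4))$. For $\lambda>0$, $\kappa\ge1$ and $y\ge0$,
\begin{align*}
\|\one(D\le\kappa)\chi(\omega/\lambda)\one(u\ge8\kappa/\lambda)\|&\le C_m\kappa^{-m},\\
\|\one(u\le\kappa/(8\lambda)-y)\chi(\omega/\lambda)\one(D\ge\kappa)\|&\le C_m(\kappa+\lambda y)^{-m}.
\end{align*}
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$. The kernel of $\chi$ from the spectral representation of $u$ to that of $D$ is
\[
\frac1{2\pi}\int\chi(\omega)\omega^{-1/2}e^{i(D\log\omega-u\omega)}d\omega .
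\]
In both regions $|D/\omega-u|\ge c(|D|+|u|)$ on $\supp\chi$. Integration by parts shows that the kernel is $O((|D|+|u|)^{-\infty})$. This bounds the Hilbert--Schmidt norms in the radial variable.
\end{proof}

\section{Commutator Estimates}\label{app:comm}

\begin{proof}[Proof of Lemma~\ref{lm:comm}]
If $f$ is entire and bounded on horizontal strips, then
\begin{equation}\label{eq:shiftD}
f(D)\,\omega^s=\omega^sf(D+is),\qquad s\in\R .
\end{equation}
This applies to the entries of $\theta=\theta_\kappa$, with bounds independent of $\kappa$. Hence $b=\theta^*\omega\theta$ satisfies $b^j\le C_j\omega^j$, and so does $\theta\omega\theta^*$. Expand $\dG(b)^{2n}$ into tensor products of powers of $b$. Each product has at most $2n$ non-trivial factors, so $\dG(b)^{2n}\le C_n\dG(\omega)^{2n}$. This proves the first assertion.

By \eqref{eq:shiftD},
\[
z:=\theta\omega\theta^*-\omega=\omega\,r_1(D-\kappa),\qquad[\omega,z]=\omega^2r_2(D-\kappa),
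\]
with matrix functions obeying $\|r_j(x)\|\le Ce^{-|x|}$. Let $Y=P-\dG(\omega n)$, $Z=\dG(zn)$ and $Y'=U_\kappa YU_\kappa^*=Y-Z$. Then
\[
\mathcal E_\kappa=\dG(z)-\tfrac12(Y+Y')\cdot\m Z+\tfrac12\sum_{i,j}\m_{ij}[Y_i,Z_j]+\phi\big((\theta-1)(g\oplus0)\big),
\]
and $[Y_i,Z_j]=-\dG([\omega,z]n_in_j)$.

For $j=1,2$ we have $\dG(\omega^jr)=(\omega^j\tilde A)^*r\tilde A$ and $\|\omega^j\tilde A\xi\|\le\|\tilde H_f^j\xi\|$. The components of $Y$ and $Y'$ map $D(\tilde H_f^2)$ into $D(\tilde H_f)$, uniformly in $\kappa$. So the first three terms contribute at most $C\|e^{-|D-\kappa|}\tilde A\Phi\|$.

Finally, $g$ and $\omega^{-1/2}g$ lie in the domain of every power of $D$. By \eqref{eq:shiftD},
\[
\|(1+\omega^{-1/2})(\theta-1)(g\oplus0)\|=O(\kappa^{-\infty}),
\]
which bounds the last term.
\end{proof}

\end{document}
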